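# Poisson statistics in generic integrable deformations of the Heisenberg chain

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove Poisson level statistics for the isotropic spin-1/2 Heisenberg ring perturbed by an arbitrarily small random combination of its own extensive conserved charges. The result gives the joint law of consecutive spacings, at any finite magnon density, in each sector of momentum and total spin. It rests on an exact quadratic identity between pairs of eigenstates, which shows that the charges separate almost all states on a scale far larger than the level spacing.

&nbsp;

The spacings between neighbouring energy levels are the most widely used test of quantum integrability. Once symmetries are resolved, a chaotic system should show the level repulsion of random matrices [1]. Berry and Tabor argued that the levels of a generic integrable system should instead fall like independent points [2].

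For a single particle the second expectation has some rigorous support. Sinai and Major obtained the Poisson law in a lattice-point model with a rough random energy curve [3]. For flat tori the pair correlation is known to be Poissonian, for almost all parameters or under Diophantine conditions [4].

For many-body systems the evidence is mostly numerical. Poilblanc, Ziman, Bellissard, Mila and Montambaux [5] found Poisson spacings at the integrable points of the Heisenberg, t–J and Hubbard chains, and outlined an argument based on Bethe quasi-momenta; see also [6]. Later studies found both confirmations and exceptions [7]. Rigorous results cover pair correlations of three Sutherland particles [8], classical random energies [9] and the localised quantum sun model [10]. For the Heisenberg ring, Mukhin, Tarasov and Varchenko proved that the transfer matrix distinguishes all multiplets [11]. A spacing law needs a quantitative form of this fact, because the mean spacing is exponentially small. Here we prove such a form and deduce the full Poisson law for generic integrable Hamiltonians arbitrarily close to the Heisenberg one.

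The Hamiltonians are built from $H_0=\sum_{n=1}^L\mathbf S_n\cdot\mathbf S_{n+1}$, with $\mathbf S_n=\boldsymbol\sigma_n/2$ and periodic boundary conditions. For an integer $s\ge0$ we always write
$$j=s/2,\qquad h=j+1/2 .$$
With an auxiliary spin $\mathbf J$ of size $j$, put
$$\mathcal M_s(u)=\prod_{n=1}^L(u+i\boldsymbol\sigma_n\cdot\mathbf J),\qquad T_s(u)=\mathrm{Tr}_{\rm aux}\,\mathcal M_s(u),\qquad t_s(x)=\frac{T_s(x+i/2)}{(x+ih)^L}.$$
These transfer matrices commute with one another, with translations and with rotations, and $T_s(u)^\dagger=T_s(\bar u)$. For real $x$ let
$$X_s(x)=-i\,t_s(x)^\dagger\,t_s'(x).$$
Up to the normalisation of the transfer matrix, these are the quasi-local charges of Ilievski, Medenjak and Prosen [12]. They satisfy $\|X_s(x)\|\le4(s+1)L$ and $X_1(0)=L/2-2H_0$. We study
$$H=H_0+\varepsilon\sum_{s,q\ge1}\sum_{p\in\mathbb Z}q^{-3}e^{-\mu(s+|p|/q)}\big(\xi_{spq}X_s(p/q)+{\rm h.c.}\big).\tag{1}$$
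Here $\mu>0$ is arbitrary, and the real and imaginary parts of the $\xi_{spq}$ are independent standard Gaussians, drawn once for all $L$. The operator $H$ is invariant under translations and rotations, and commutes with all transfer matrices. Almost surely $\|H-H_0\|=O(\varepsilon L)$.

A *sector* is the space of highest-weight states with a given momentum and total spin $L/2-M$. Its dimension is denoted by $D$. We assume $M\ge L^{0.97}$, which includes every positive magnon density, and in particular the singlets. For large $L$,
$$D\ge L^{-3}\binom LM\ge L^{-3}2^M.\tag{2}$$
Indeed, there are at least $\binom LM/(L+1)$ highest-weight states of this spin, and a nontrivial translation fixes at most $\binom LM^{1/2}$ configurations with $M$, or with $M-1$, down spins.

Let $E_1\le\dots\le E_D$ be the levels in a sector. We unfold them by a local average:
$$\Delta_i=(E_{i+1}-E_i)\,\frac{\#\{l:|E_l-E_i|\le w\}}{2w},\qquad w=D^{-1/5}.$$

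**Theorem 1.** *Fix $\varepsilon,\mu>0$ and let $L\to\infty$ along any sequence of sectors with $M\ge L^{0.97}$. For every $k$ and every bounded continuous $f$,*
$$\frac1D\sum_{i\le D-k}f(\Delta_i,\dots,\Delta_{i+k-1})\longrightarrow\int_{\mathbb R_+^k}f(x)\,e^{-x_1-\dots-x_k}\,dx\tag{3}$$
*in probability. The same holds if $\varepsilon$ depends on $L$ and $\exp(-L^{24/25})\le\varepsilon\le1$.*

This follows from two results. In the first, a *state* is a normalised joint eigenvector of the transfer matrices, and a superscript denotes the eigenvalue in that state.

**Theorem 2.** *Put $R=\lfloor L^{1/25}\rfloor$. In each such sector one can discard $o(D)$ states so that any two remaining states $\alpha\ne\beta$ satisfy*
$$\max|X_s^\alpha(x)-X_s^\beta(x)|\ge e^{-CL/R}.$$
*Here $C$ is absolute, and the maximum is over $1\le s\le R+1$ and $x\in L^{-3}\mathbb Z$ with $|x|\le R^2$.*

**Theorem 3.** *Let $E_\alpha=e_\alpha+\langle\xi,v_\alpha\rangle$ for $1\le\alpha\le D$, where $\xi$ is standard Gaussian in $\mathbb R^n$ and $e_\alpha,v_\alpha$ are deterministic. Suppose that $D\to\infty$ and*
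$$n,\ |e_\alpha|,\ |v_\alpha|\le K,\qquad |v_\alpha-v_\beta|\ge K^{-1}\quad(\alpha\ne\beta),\qquad\log K=o(\log D).$$
*Then (3) holds in probability, even if $o(D)$ arbitrary levels are added.*

To deduce Theorem 1, condition on all couplings except those with $q=L^3$, $s\le R+1$ and $|p|/q\le R^2$. The eigenvalues are affine in the remaining couplings, which are polynomially many and have weights at least $\varepsilon e^{-CR^2}$. Theorem 2 gives the hypotheses of Theorem 3 with $K=e^{CL/R}$, and (2) gives $\log K=o(\log D)$.

&nbsp;

We turn to Theorem 2, starting with the known facts that we need. On the product of spins $s/2$ and $m/2$, let $P_l$ project on total spin $l$, and put
$$\mathcal R_{s,m}(z)=\sum_lP_l\prod_{k=l+1}^{(s+m)/2}\frac{z-ik}{z+ik}.$$
The matrix $U_s(x)=\mathcal M_s(x+i/2)/(x+ih)^L$ is the product of $\mathcal R_{s,1}(x)$ over the sites. We use three standard facts about fusion [13].

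- The exchange relation $\mathcal R_{s,m}(x-y)U_s(x)U_m(y)=U_m(y)U_s(x)\mathcal R_{s,m}(x-y)$ holds.
- The product $\mathcal R_{1,m}(z+ih)\mathcal R_{s,m}(z)$ is block triangular for $\mathbb C^2\otimes\mathbb C^{s+1}=\mathbb C^{s+2}\oplus\mathbb C^s$, in the same direction for all $m$. Its diagonal blocks are $\mathcal R_{s+1,m}(z+i/2)$ and $\chi_m(z+ih)\mathcal R_{s-1,m}(z-i/2)$, where $\chi_m(z)=\frac{z-i(m+1)/2}{z+i(m-1)/2}$.
- With $T_0(u)=u^L$ and $T_{-1}=0$,
$$T_1(x+ih)T_s(x)=(x+ij)^LT_{s+1}(x+\tfrac i2)+(x+ij+i)^LT_{s-1}(x-\tfrac i2),\tag{4}$$
$$\frac{T_s(u+\frac i2)T_s(u-\frac i2)}{(u^2+h^2)^L}=1+Y_s(u),\qquad Y_s(u):=\frac{T_{s-1}(u)T_{s+1}(u)}{(u^2+h^2)^L}.\tag{5}$$

By [11], distinct highest-weight states have distinct eigenvalues $T_1(u)$, and the Baxter equation of each has polynomial solutions $P,Q$ of degrees $L-M+1$ and $M$. By (4) these can be normalised so that
$$T_s(x)=P(u)Q(v)-P(v)Q(u),\qquad u=x+ih,\quad v=x-ih.\tag{6}$$
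Since $T_0=x^L$, the part of (6) of top degree $L+1$ depends only on $L$ and $M$.

Each entry of $\mathcal M_s(u)$ has norm at most $\max(|u+ij|,|u-ij-i|)^L$. The entries at $\bar u$ are, up to sign and position, the adjoints of those at $u$. Writing $\omega=|\mathrm{Re}\,u+ih|$, we therefore have the entrywise bounds
$$\omega^L\ \text{ on }\ \mathrm{Im}\,u=\pm\tfrac12,\qquad(\omega+C)^L\ \text{ for bounded }\mathrm{Im}\,u.\tag{7}$$

Finally, $t_s$ is a polynomial of degree at most $L$ in $e^{i\vartheta}=(x-ih)/(x+ih)$, equal to $s+1$ at $\vartheta=0$. Trigonometric polynomials $f$ of degree at most $L$ obey three classical inequalities [14]:

- Bernstein's inequality, $\sup|f'|\le L\sup|f|$.
- Videnskii's inequality, $\sup_I|f'|\le CL^2\sup_I|f|$ on arcs $I$ of length at least one.
- Remez's inequality, $\sup|f|\le e^{CL\gamma}\sup_I|f|$ when the complement of $I$ has length $\gamma\le1$.

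Below, $L$ is large, and $\Lambda$ denotes a factor $e^{CL/R}$ whose absolute constant may change from line to line. Put $\delta=L^{-3/5}$. We call a state *regular* if
$$|Y_s(u)|\le e^{-R}\quad\text{for }1\le s\le R+1,\ \ |\mathrm{Re}\,u|\le R^2,\ \ |\mathrm{Im}\,u|\le\tfrac12-\delta .$$
The next two lemmas establish, in the form we need, the picture of zeros in a strip that is familiar from the analysis of fusion hierarchies [15].

**Lemma 1.** *All but $o(D)$ states of the sector are regular.*

*Proof.* Give each site the density matrix $\varrho=\mathrm{diag}(p_+,p_-)$, with $p_-=M/L=1-p_+$. Let $y=\mathrm{Im}\,u\in[-\frac12,\frac12]$ and $\mathcal L=u+i\boldsymbol\sigma\cdot\mathbf J$. Choose $\lambda\in[p_-/p_+,1]$ with
$$p_+\lambda-p_-/\lambda=2y(p_+-p_-).$$
Then $a=p_+\lambda+p_-/\lambda$ satisfies $a^2=4y^2(p_+-p_-)^2+4p_+p_-\le1$. The matrix $\mathrm{tr}_{\rm site}(\varrho\,\mathcal L^\dagger\lambda^{J^z}\mathcal L)$ is diagonal. Its entry at $J^z=n$ is
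$$\lambda^n\big[|u|^2+n^2+a(j(j+1)-n^2)\big]\le\lambda^n\big[|u|^2+j(j+1)\big].$$
Iterate over the sites and use $T_s^\dagger T_s\le(s+1)\mathrm{Tr}_{\rm aux}\mathcal M_s^\dagger\mathcal M_s$. This gives
$$\mathrm{tr}\,\varrho^{\otimes L}T_s(u)^\dagger T_s(u)\le(s+1)^2L^s\big[|u|^2+j(j+1)\big]^L.$$

Each state of the sector has weight $p_+^{L-M}p_-^M\ge L^{-5}/D$, by (2). Divide by the last bracket, integrate over $|\mathrm{Re}\,u|\le R^2+1$, $|y|\le\frac12$, and sum over $1\le s\le R+2$. Markov's inequality and the submean inequality on discs of radius $1/L$ show that all but $o(D)$ states satisfy
$$|T_s(u)|^2\le L^{2R}\big[|u|^2+j(j+1)\big]^L$$
for these $s$, with $|\mathrm{Re}\,u|\le R^2$ and $|y|\le\frac12-\delta$. For $s=0$ this is trivial. With $A=|u|^2+h^2\le2R^4$ we obtain
$$|Y_s(u)|\le L^{2R}\Big(\frac{A^2-h^2}{A^2-4h^2y^2}\Big)^{L/2}\le L^{2R}e^{-L\delta/(4R^8)}\le e^{-R}.\qquad\square$$

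We rewrite (4) as
$$G_s(x):=\frac{T_1(x+ih)T_s(x)}{(x+ij)^L(x+ij+i)^L}=t_{s+1}(x)+f_s(x),\qquad f_s(x)=\frac{T_{s-1}(x-i/2)}{(x+ij)^L}.\tag{8}$$

**Lemma 2.** *Take a regular state and $1\le s\le R$. On $|\mathrm{Re}\,x|\le4R$, $|\mathrm{Im}\,x|\le\delta$ we have $G_s=f_s(1+e^{iz})$, where $z$ is analytic and*
$$|x-x'|\le|z(x)-z(x')|\le CL|x-x'|.\tag{9}$$
*The zeros of $T_s$ in $|\mathrm{Re}\,x|\le4R$, $|\mathrm{Im}\,x|\le\frac12$ are real, simple and at least $c/L$ apart. At each of them $|G_s'|\ge1$.*

*Proof.* By (5), none of $T_0,\dots,T_{R+1}$ vanishes in $\delta\le|\mathrm{Im}\,u|\le1-\delta$, $|\mathrm{Re}\,u|\le R^2$. The functions $t_{s+1}$ and $f_s$ are rational of degree at most $L$. Hence
$$e^{iz(x)}=\frac{t_{s+1}(x)}{f_s(x)}=\frac{Y_s(x+i/2)}{1+Y_{s-1}(x)}$$
defines an analytic function with $|z'|,|z''|\le CL$ on $|\mathrm{Re}\,x|\le4R$, $|\mathrm{Im}\,x|\le\frac14$.

For real $x$, (5) gives $|t_{s+1}|^2=1+Y_{s+1}$ and $|f_s|^2=1+Y_{s-1}$, so $\mathrm{Im}\,z(x)=O(e^{-R})$. Regularity gives $\mathrm{Im}\,z(x-i\delta)\ge2$. Since $L\delta^2\to0$, Taylor's formula yields $-\mathrm{Re}\,z'\ge1/(2\delta)$ throughout $|\mathrm{Im}\,x|\le\delta$. This proves (9).

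The zeros of $G_s$ in this rectangle are thus simple, $c/L$ apart and within $O(e^{-R})$ of the real axis, with $|G_s'|=|f_sz'|\ge1$. The stated zeros of $T_s$ are among them. They are real because $T_s$ is a real polynomial and a conjugate pair would be too close together. $\square$

The central step is an identity valid for all states, regular or not. Fix a state $\alpha$, an integer $m\ge1$ and a real $y$. Define
$$r_s(z)=\mathcal R_{s,m}^{-1}\mathcal R_{s,m}'=\sum_lP_l\sum_{k=l+1}^{(s+m)/2}\Big(\frac1{z-ik}-\frac1{z+ik}\Big),$$
$$a_s(x)=\langle\alpha|\,\mathrm{Tr}\big[r_s(x-\tfrac i2-y)\,\mathcal M_s(x)\,U_m(y)\big]\,|\alpha\rangle,\qquad a_0=a_{-1}=0.$$
The trace is over both auxiliary spaces. Perturbations of the transfer matrix of this kind appear in Pozsgay's construction of current operators [16]. We use $a_s$ as a Green function.

**Lemma 3.** *Let $\beta$ have the same total spin as $\alpha$, and put $V(u)=\big(T_1^\beta(u)-T_1^\alpha(u)\big)/(u^2+\frac14)^L$. Then*
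$$t_m^\beta(y)-t_m^\alpha(y)=\frac1{2\pi i}\sum_{s\ge1}\int_{\mathrm{Im}\,x=1/L}a_s(x)\,T_s^\beta(x)\,V(x+ih)\,V(x-ih)\,dx.\tag{10}$$

*Proof.* We first derive a recurrence for $a_s$. Form the same trace with $\mathcal M_1(x+ih)\mathcal M_s(x)$ in place of $\mathcal M_s(x)$, and with the corresponding product $\mathcal R_{1,m}\mathcal R_{s,m}$ in place of $\mathcal R_{s,m}$. The logarithmic derivative of this product is $\mathcal R_{s,m}^{-1}r_1\mathcal R_{s,m}+r_s$. The exchange relation and cyclicity of the trace remove the conjugation. We can also evaluate the trace on the two diagonal blocks. Equating the results gives
$$\begin{aligned}a_1(x+ih)T_s^\alpha(x)+T_1^\alpha(x+ih)a_s(x)={}&(x+ij)^La_{s+1}(x+\tfrac i2)\\&+(x+ij+i)^L\big[a_{s-1}(x-\tfrac i2)+g(x+ih)T^\alpha_{s-1}(x-\tfrac i2)\big].\end{aligned}\tag{11}$$
Here $g(u)=t_m^\alpha(y)\,(\chi_m'/\chi_m)(u-\frac i2-y)$, which is $O(u^{-2})$ at infinity. The poles of $g$ and of all the $a_s$ have real part $y$.

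In $-1<\mathrm{Im}\,x<\frac32$, the only pole of any $a_s$ is at $x=y-i/2$, for $s=m$. There $r_m$ has residue $-P_0$. On the auxiliary singlet bra, the two site factors of $\mathcal M_m(y-\frac i2)\mathcal M_m(y+\frac i2)$ multiply to $y^2+(\boldsymbol\sigma\cdot\mathbf J+\frac12)^2=y^2+h^2$. Therefore
$$\mathop{\rm Res}_{x=y-i/2}a_m=-(y-ih)^L,\qquad h=(m+1)/2.\tag{12}$$

Now write any family $F_s(x)$ as $F(u,v)$, with $u,v$ as in (6). Introduce the Baxter operator
$$B_uF=\frac{F(u+i,v)}{(u+\frac i2)^L}+\frac{F(u-i,v)}{(u-\frac i2)^L}-\frac{T_1^\alpha(u)F(u,v)}{(u^2+\frac14)^L},$$
and the same operator $B_v$ in the second variable. Put $b=T^\beta-T^\alpha$, so that $b_0=b_{-1}=0$. Equation (4) and its conjugate give $B_uT^\alpha=B_vT^\alpha=0$, as well as
$$B_vb=V(v)T^\beta,\qquad B_uB_vb=V(u)V(v)T^\beta .$$
By (11), for $s\ge0$,
$$B_ua=\frac{a_1(u)\,T^\alpha(u,v)}{(u^2+\frac14)^L}-\frac{g(u)\,T^\alpha(u-i,v)}{(u-\frac i2)^L}.\tag{13}$$
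Hence $B_vB_ua=0$ for $s\ge1$. The integrand in (10) consequently equals
$$aB_uB_vb-bB_vB_ua=\Phi_s(x)-\Phi_{s-1}(x-\tfrac i2)+\Psi_s(x)-\Psi_{s-1}(x+\tfrac i2),$$
where
$$\Phi=V(v)\,\frac{a(u,v)T^\beta(u+i,v)-a(u+i,v)T^\beta(u,v)}{(u+\frac i2)^L},$$
$$\Psi=\frac{(B_ua)(u,v)\,b(u,v-i)-(B_ua)(u,v-i)\,b(u,v)}{(v-\frac i2)^L}.$$

We check the decay at fixed $L,m,y$ as $\omega=|\mathrm{Re}\,x+ih|\to\infty$.

- The first three coefficients of $T_1$ depend only on $L$ and the total spin, so $V=O(\omega^{-L-3})$. Also $r_s=O(\omega^{-1})$, $a_s=O(\omega^L)$ and $T_s=O(\omega^{L+1})$. Thus $\Phi=O(\omega^{-2})$.
- By (6), $b(u,v)$ has degree at most $L$, so its discrete Wronskians with $T^\alpha$ have degree at most $2L$. The coefficients in (13) are $O(\omega^{-L-2})$. Thus $\Psi=O(\omega^{-2})$.

We may therefore shift contours, and the boundary term at large $s$ tends to zero. Let $\eta=1/L$, and let $\int_\eta$ denote integration along $\mathrm{Im}\,x=\eta$. The sum in (10) becomes
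$$\sum_{s\ge1}\Big[\Big(\int_\eta-\int_{\eta-1/2}\Big)\Phi_s+\Big(\int_\eta-\int_{\eta+1/2}\Big)\Psi_s\Big]-\int_{\eta-1/2}\Phi_0-\int_{\eta+1/2}\Psi_0 .$$
The last two terms cancel, because
$$\Psi_0=-\Phi_0=a_1(x+\tfrac i2)\,b_1(x-\tfrac i2)/(x^2+1)^L$$
has no pole between their lines. For $s\ge1$, $\Phi_s$ has no pole in its strip. The only pole of a $\Psi_s$ in its strip comes from the term
$$-\frac{a_s(x-i)\,b_s(x)}{(u-\frac i2)^L(v-\frac i2)^L}$$
at $s=m$, $x=y+i/2$. By (12) its residue is $b_m(y+\frac i2)/(y+ih)^L=t_m^\beta(y)-t_m^\alpha(y)$. $\square$

The left side of (10) is linear in the difference between the states, while the right side is quadratic. This prevents the difference from being very small.

**Lemma 4.** *Distinct regular states of a sector satisfy*
$$\kappa:=\max_{1\le m\le R+1}\ \sup_{y\in\mathbb R}|t_m^\beta(y)-t_m^\alpha(y)|\ge\Lambda^{-1}.$$

*Proof.* We have $\kappa>0$ by [11]. Suppose that $\kappa\le e^{-C_0L/R}$ with $C_0$ large. The constants below do not depend on $C_0$.

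Choose $m$ attaining the maximum. By Bernstein's inequality, $|t_m^\beta(y)-t_m^\alpha(y)|\ge\kappa/2$ on a set of measure at least $1/(2L)$. Pick $y$ in this set, at distance at least $L^{-4}$ from the real zeros of $T_1^\alpha,\dots,T_R^\alpha$. We show that the right side of (10) is at most $\Lambda\kappa^2$, which is a contradiction for large $C_0$.

The maximum principle in $e^{i\vartheta}$ gives
$$|b_s(u)|\le\kappa\max(|u+ij|,|u-ij-i|)^L\qquad(s\le R+1).\tag{14}$$

*The region $s>R$ or $|\mathrm{Re}\,x|>R$.* The difference $t_1^\beta-t_1^\alpha$ vanishes to third order at $\vartheta=0$. Bernstein's inequality therefore gives $|b_1(u)|\le8\kappa L^3|u+\frac i2|^{L-3}$ for $\mathrm{Im}\,u\ge\frac12$, and the conjugate bound for $\mathrm{Im}\,u\le-\frac12$. On the contour, $\|r_s\|\le4m$ and $\|\mathcal M_s\|\le(\omega+1)^L$. Since $\omega\ge R/2$, the integrand is at most
$$C\kappa^2L^6m^2(s+1)^2\omega^{-6}\Big(\frac{\omega+1}{\omega-1}\Big)^{4L}\le\Lambda\kappa^2\omega^{-4}.$$
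This region contributes at most $\Lambda\kappa^2$.

*A rectangle around the remaining region.* Fix $s\le R$. At $\pm2R+i/2$, regularity gives $|T_s^\alpha|\ge\omega^L/2$. On discs of fixed radius about these points, (7) gives $|T_s^\alpha|\le\Lambda\omega^L$. We use the minimum modulus theorem [17]: if $f$ is analytic, $f(0)=1$ and $|f|\le e^A$ on $|x|\le4e$, then $|f|\ge e^{-CA}$ on $|x|\le2$ outside discs of total radius $1/10$.

It provides $x_\pm$ within $\frac12$ of $\pm2R$ such that $|T_s^\alpha|\ge\Lambda^{-1}\omega^L$ on the vertical sides of
$$\Omega=\{x_-\le\mathrm{Re}\,x\le x_+,\ |\mathrm{Im}\,x|\le\tfrac12\}.$$
We may also keep these sides at distance $L^{-2}$ from the zeros of $T_s^\alpha$. On the horizontal sides $|T_s^\alpha|\ge\omega^L/2$. Put
$$\tau=\frac{b_s}{T_s^\alpha},\qquad\psi=\frac{a_s}{T_s^\alpha}\cdot\frac{x-y+i/2}{x-y+i}.$$
The last factor removes the possible pole of $a_s$. By (7) and (14),
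$$|\tau|\le\Lambda\kappa,\qquad|\psi|\le\Lambda\qquad\text{on }\partial\Omega.$$

*The bound on $a_s$.* At a zero $x_0\in\Omega$ of $T_s^\alpha$, (8) and (11) give
$$G_s^{\alpha\,\prime}(x_0)\,\frac{a_s(x_0)}{T_s^{\alpha\,\prime}(x_0)}=\frac{a_{s+1}(x_0+\frac i2)}{(x_0+ij+i)^L}+\frac{a_{s-1}(x_0-\frac i2)+g(x_0+ih)T_{s-1}^\alpha(x_0-\frac i2)}{(x_0+ij)^L}.$$
The right side is at most $L^C$, by (7) and the choice of $y$. By Lemma 2 the residues of $\psi$ are at most $L^C$. Subtracting the polar parts and using the maximum principle, we get
$$|a_s/T_s^\alpha|\le\Lambda\qquad\text{for }\mathrm{Im}\,x=1/L,\ |\mathrm{Re}\,x|\le R.\tag{15}$$

*Matching the zeros.* By (8) and (14), $G_s^\beta-G_s^\alpha=O(\kappa)$ for $|\mathrm{Im}\,x|\le1/L$. Each zero of $T_s^\alpha$ or $T_s^\beta$ in $\Omega$ therefore has an integer label $n$ with $z^\alpha=(2n+1)\pi+O(\kappa)$. By (9), zeros with equal labels are $O(\kappa)$ apart, and zeros with different labels are at least $c/L$ apart. Zeros of the same polynomial have different labels. Pair the zeros with equal labels.

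Suppose that some zero is unpaired, and let $x_0$ be the leftmost such zero. We use a Chebyshev-type test function, as in work on polynomials with restricted coefficients [18]. The function
$$p(x)=\cos\big(L^{3/5}\sqrt{x-x_0-c/L}\,\big)$$
is entire, with $|p'|\le\Lambda$ on $\Omega$. The argument principle gives
$$\sum_{T_s^\beta(x)=0}p(x)-\sum_{T_s^\alpha(x)=0}p(x)=-\frac1{2\pi i}\oint_{\partial\Omega}p'\log(1+\tau)\,dx=O(\Lambda\kappa),$$
where the sums run over $\Omega$. The paired zeros contribute $O(\Lambda\kappa)$. The unpaired zeros other than $x_0$ contribute at most $2L$. But $p(x_0)=\cosh(\sqrt c\,L^{1/10})$ is much larger than $L$. Hence all zeros are paired.

Denote the pairs by $x^\alpha,x^\beta$. The function $(1+\tau)\prod(x-x^\alpha)/(x-x^\beta)$ is analytic in $\Omega$ and equals $1+O(\Lambda\kappa)$ on $\partial\Omega$. It follows that $|\tau|\le\Lambda\kappa$ for $\mathrm{Im}\,x=\pm1/L$, $|\mathrm{Re}\,x|\le R$. On these segments,
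$$V(x+ih)\,T_s^\alpha(x)=\frac{G_s^\beta}{1+\tau}-G_s^\alpha=O(\Lambda\kappa).$$
By conjugation the same holds for $V(x-ih)T_s^\alpha(x)$. The integrand of (10) is the product of these two quantities with $(1+\tau)\,a_s/T_s^\alpha$. By (15) it is $O(\Lambda\kappa^2)$. $\square$

*Proof of Theorem 2.* Discard the irregular states. Let $\kappa_0$ be the maximum in the theorem for two remaining states. We may assume $\Lambda\kappa_0\le1$, since otherwise there is nothing to prove.

For $s\le R+1$, the function $Z=\bar t_s\,\partial_\vartheta t_s=iX_s\,(x^2+h^2)/(2h)$ is a trigonometric polynomial of degree at most $L$. The interval $|x|\le R^2$ is an arc $I$ whose complement has length $O(1/R)$. Videnskii's inequality passes from the grid to $I$, and Remez's inequality passes from $I$ to the circle. Thus $|Z^\beta-Z^\alpha|\le\Lambda\kappa_0$ everywhere. Integrating the real part from $\vartheta=0$ gives $|t_s^\beta|^2-|t_s^\alpha|^2=O(\Lambda\kappa_0)$.

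On $I$ both moduli are close to one, and $\partial_\vartheta\log t_s=Z/|t_s|^2$. Hence $t_s^\beta-c\,t_s^\alpha=O(\Lambda\kappa_0)$ on $I$, for some constant $c$. Remez's inequality extends this to the circle, and evaluation at $\vartheta=0$ gives $c=1+O(\Lambda\kappa_0)$. So $\kappa\le\Lambda\kappa_0$, and Lemma 4 finishes the proof. $\square$

&nbsp;

It remains to pass from separation to Poisson statistics. Benjamini, Schramm and Sodin proved a Poisson law for random projections of points on a sphere, most pairs of which are far apart [19]. Our vectors may be almost parallel. We deal with this by a regularised form of Forster's radial isotropic position [20], chosen separately at each energy.

*Proof of Theorem 3.* The notation of the previous proofs is no longer in force. Append a coordinate $1$ to every $v_\alpha$, which shifts all levels equally. Enlarging $K$, we may assume
$$K\ge\log D,\qquad1\le|v_\alpha|\le K,\qquad\mathrm{dist}(v_\beta,\mathbb Rv_\alpha)\ge1/K\quad(\alpha\ne\beta).\tag{16}$$
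Outside an event of probability $e^{-cK^2}$, we have $|\xi|\le K$ and all levels lie in $[-2K^2,2K^2]$.

*The smooth density.* Fix a real Schwartz function $\phi$ with $\hat\phi=1$ on $[-1,1]$. For a set $\mathcal C$ of indices, let $N_{\mathcal C}(I)$ count its levels in $I$, and put
$$\rho_{\mathcal C}(E,\xi)=\frac1D\sum_{\alpha\in\mathcal C}K^2\phi\big(K^2(E-E_\alpha)\big).$$
We omit the subscript for the full set. This function is bounded by $CK^2|\mathcal C|/D$ and has Lipschitz constant $CK^5|\mathcal C|/D$ in $(E,\xi)$. For $|t|\ge K^2$, separation gives
$$\mathbb E\Big|\frac1D\sum_{\alpha\in\mathcal C}e^{itE_\alpha}\Big|^2\le\frac1D+e^{-t^2/2K^2}\le\frac2D .$$
By Plancherel, the discrepancy $F(E)=N_{\mathcal C}((-\infty,E])/D-\int_{-\infty}^E\rho_{\mathcal C}$ satisfies $\mathbb E\int F^2\le C/(DK^2)$. Monotonicity of the counting function gives $\sup|F|^3\le CK^2\int F^2$. Therefore
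$$\mathbb P\big(\sup|F|>D^{-1/4}\big)\le CD^{-1/4}.\tag{17}$$

*Types.* Fix large integers $k_0$ and $d$ with $d^{1/4}\ge2(k_0+1)$, and set $r=K^{-3d-12}$. Constants may depend on $k_0$ and $d$ until we say otherwise.

For a $d\times n$ standard Gaussian matrix $\Pi$ and $\alpha\ne\beta$, the probability that $|\Pi(v_\alpha-v_\beta)|\le\sqrt d\,r$ is $O((Kr)^d)$. So we can fix $\Pi$, with $\|\Pi\|\le K$, for which the fraction of such pairs is $O((Kr)^d)$. Within the ball of radius $K^2$, a slab of width $O(r)$ meets $O((K^2/r)^{d-1})$ cubes of a grid of side $r$. By Cauchy–Schwarz, every such slab contains a fraction $O(K^{-7})$ of the vectors $\Pi v_\alpha$.

The *type* $w_\alpha$ of $\alpha$ is a point of $r^2\mathbb Z^d$ nearest to $\Pi v_\alpha$. There are at most $K^C$ types.

*Conditioning.* Write $\xi=\sqrt{1-\sigma^2}\,\xi'+\sigma\xi''$, with independent standard Gaussians and $\sigma=K^{-10}$. Let $J=[E,E+\ell]$ with $\ell=K^{-A}$, where the constant $A\ge10$ is chosen below. Apply (17) to the set $\mathcal C$ of indices of each type. For $\xi'$ outside a set of probability $o(1)$, the following holds for all $E$ with conditional probability at least $1-D^{-1/10}$:
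$$\sum_{\mathcal C}\Big|\frac{N_{\mathcal C}(J)}{D\ell}-\rho_{\mathcal C}(E,\xi')\Big|\le CK^{-4}.\tag{18}$$

Fix such a $\xi'$, and fix $E$ with $\lambda:=\rho(E,\xi')\ge K^{-3}$. The other energies contribute $o(1)$ to $\int|\rho|$. Let $\nu$ be the probability measure on types proportional to $\max(\rho_{\mathcal C}(E,\xi'),0)$. On the event (18), $J$ contains $(1+o(1))D\ell\lambda$ levels, and their types have distribution $\nu$ up to $o(1)$ in total variation. Since $\nu(\mathcal C)\le CK^5|\mathcal C|/D$, slabs of width $O(r)$ have $\nu$-measure $o(1)$.

*A change of metric.* Over positive definite $d\times d$ matrices $S$, minimise
$$d\,\mathbb E_\nu\log\big(\langle Sw,w\rangle+r^2\,\mathrm{Tr}\,S\big)-\log\det S.$$
This function is scale invariant, and on $\mathrm{Tr}\,S=1$ it tends to infinity as $\det S\to0$. At a minimiser of trace one, differentiation gives
$$d\,\mathbb E_\nu\frac{ww^T+r^2I}{\langle Sw,w\rangle+r^2}=S^{-1}.$$
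Since $\|S\|\ge1/d$, we have $|S^{1/2}w|\ge r$ outside a slab of width $O(r)$. For types satisfying this inequality, put $\hat w=S^{1/2}w/|S^{1/2}w|$. The last display implies $\mathbb E_\nu\hat w\hat w^T\le2I/d$, with the expectation restricted to those types.

Call two indices *compatible* if both unit vectors are defined and $|\langle\hat w_\alpha,\hat w_\beta\rangle|\le d^{-1/4}$. By Markov's inequality, two independent samples from $\nu$ are incompatible with probability at most $\eta:=5d^{-1/2}$.

A *clique* is an ordered tuple of pairwise compatible indices. For a clique of size at most $k_0+1$, the Gram matrix of the $\hat w_\alpha$ is at least $I/2$. Also $S^{1/2}\Pi v_\alpha/|S^{1/2}w_\alpha|=\hat w_\alpha+O(r)$. The vectors $v_\alpha$ of such a clique therefore span a parallelepiped of volume at least $\theta=(r/2K)^{k_0+1}$.

Call a tuple *free* if this volume is at least $\theta K^{-3}$. All these cliques are free, and by (16) so are all pairs of distinct indices.

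*Counting tuples.* Take $B\subset J$ with $b=D\lambda|B|$ bounded. Let $N$ be the number of levels in $B$. Let $n_k$ and $c_k$ count the free $k$-tuples and the $k$-cliques among them, for $k\le k_0+1$.

Given $\xi'$, the energies of a free tuple have a Gaussian density with gradient at most $K^C$, where $C$ does not depend on $A$. Their probability of all lying in $B$ is thus $(|B|/\ell)^k$ times that of all lying in $J$, up to $O(|B|^k\ell K^C)$. Choose $A$ large, sum over tuples and use (18). Its exceptional event is negligible because $K=D^{o(1)}$. With expectations conditional on $\xi'$,
$$b^k(1-k^2\eta)-o(1)\le\mathbb Ec_k\le\mathbb En_k\le b^k+o(1).\tag{19}$$

We must exclude the possibility that these means come from rare large values of $N$. For $k\le k_0$ we claim that
$$(N-k)\,c_k\le n_{k+1}+kN(n_k-c_k).\tag{20}$$
Take a clique $(\alpha_1,\dots,\alpha_k)$ in $B$ and a further level $\beta$ in $B$. If the enlarged tuple is free, it is counted by $n_{k+1}$. Otherwise $\beta$ is incompatible with some $\alpha_i$, and $v_\beta$ lies within $K^{-3}$ of its projection $\sum_l\gamma_lv_{\alpha_l}$ on the span of the clique. By (16), $|\gamma_l|\ge K^{-3}$ for some $l\ne i$. Replacing $\alpha_l$ by $\beta$ then gives a free tuple that is not a clique. Each such tuple arises at most $kN$ times, which proves (20).

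For $N>N_0\ge2k_0$, (20) gives $c_k\le n_{k+1}/(N_0-k)+2k(n_k-c_k)$. Moreover $B$ contains an incompatible pair with probability at most $\mathbb E(n_2-c_2)\le4b^2\eta+o(1)$. When it contains none, $c_k=N(N-1)\cdots(N-k+1)$. Hence, for $0\le k\le k_0$,
$$\mathbb E\big[N(N-1)\cdots(N-k+1);\,N\le N_0\big]=b^k+O_k(N_0^{-1})+O_{k,N_0}(\eta)+o(1),$$
with implied constants independent of $d$. Apply the Bonferroni inequalities on $\{N\le N_0\}$, choosing first $k_0$, then $N_0$, then $d$. For any $\epsilon>0$ and all large $D$ we obtain
$$\big|\mathbb P(N=0\mid\xi')-e^{-b}\big|\le\epsilon,\tag{21}$$
uniformly over the admitted $\xi'$, $E$ and $B$.

*From empty windows to spacings.* Let $B_0$ be a finite union of bounded intervals. Apply (21) to $E'+B_0/(D\lambda)$ with $E'\in J$, and to the union of two disjoint such translates. The fraction of $E'\in J$ for which the translate is empty is then $e^{-|B_0|}+O(\sqrt\epsilon)+o(1)$ in conditional $L^2$. Replacing $\lambda$ by $\rho(E',\xi)=\lambda(1+o(1))$ changes this fraction by $o(1)$. We now integrate over $E$ with weight $\lambda$.

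For fixed $\xi$, draw $E'$ with density proportional to $\rho\,\mathbf 1_{\rho\ge K^{-3}}$, and consider the point process $\{D\rho(E')(E_\alpha-E')\}$. We have shown that its probability of missing $B_0$ tends to $e^{-|B_0|}$, in probability over $\xi$. Its mean number of points in $B_0$ tends to $|B_0|$, by Fubini and (17).

By Kallenberg's criterion [21], these two properties for all $B_0$ with rational endpoints imply convergence to the unit Poisson process. We apply the criterion along almost surely convergent subsequences. The number of points in $[0,1]$ converges in law and in mean, so it is uniformly integrable. Summing $f$ of the next $k$ gaps over those points and averaging over $E'$ proves (3), with $D\rho(E_i)(E_{i+1}-E_i)$ in place of $\Delta_i$.

Wherever $\rho\ge K^{-3}$, (17) shows that the local average defining $\Delta_i$ equals $D\rho(E_i)(1+o(1))$. Finally, $o(D)$ added levels alter only $o(D)$ strings of $k$ gaps. Summed over the original levels with $\rho\ge K^{-3}$, each added level changes the local averages by a total relative amount $O(1)$. All but $o(D)$ of these averages therefore change by a factor $1+o(1)$. $\square$

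&nbsp;

In summary, the Poisson law seen numerically in [5] holds rigorously for generic integrable deformations of the Heisenberg ring, at any magnon density and within each symmetry sector. In particular the ratio of the smaller to the larger of two consecutive gaps, which needs no unfolding, has limiting density $2/(1+x)^2$ on $[0,1]$ and mean $2\ln2-1$. The deformation may be as small as $\exp(-L^{24/25})$, but our argument does not reach $\varepsilon=0$. Nor does it treat the t–J and Hubbard chains, or the GOE statistics of non-integrable models. Since Theorem 3 uses nothing about the model, the Poisson law for other integrable hierarchies reduces to a separation estimate like Theorem 2.
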